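\documentclass[leqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\invq}{/\!\!/}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fM}{\mathfrak M}
\newcommand{\Mb}{\overline M}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\sst}{\mathrm{ss}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\End}{End}
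\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{GW invariants of invariant quotients in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let a connected reductive group $G$ act on a smooth complex projective
variety $X$, with a linearization in a very ample line bundle, and suppose
that the action on $X^\sst$ is free. Halic \cite{Ha} asked how the
Gromov--Witten invariants of $\hat X=X\invq G$ can be read off from $X$.
His main theorem (Theorem 4.1 of the preprint, to which all my references
apply) proposes the genus zero identity
\[
GW^{0,k}_{\hat X,\hat A}(\hat\alpha)=GW^{0,k}_{X,A}(\alpha\cup\zeta),
\tag{$*$}
\]
where $\zeta$ is the class of a slice to the orbits. The class $\hat A$ must
come from a rational curve in $X^\sst$. Three further hypotheses,
(a2)--(a4), exclude components of the moduli spaces which are too large or
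lie in the boundary. In higher genus he treats a torus $T$ and a fixed
smooth curve $C$ under similar hypotheses, replacing $X$ by the $X$-bundle
associated to a family of $T$-bundles on $C$ \cite[Theorem 7.2]{Ha}.

This article proves an identity of the same shape for every $G$, every genus
and every class. The curve varies in $\Mb_{g,k}$, and freeness of the action
is the only hypothesis.

Two observations dictate the form of the result. First, a map to $\hat X$ is
a $G$-bundle together with a section of the associated $X^\sst$-bundle.
Halic's dimension count shows that using only the trivial bundle loses
$g\dim G$ parameters, so one must integrate over sections of a family of
$X$-bundles. Second, a slice at one point does not keep the rest of the curve
out of the unstable locus. In fact $(*)$ fails even under (a2)--(a4): in the
first example of \cite{Ha} it reads $12=18$ (see \ref{ss:example}). What is
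needed is a slice on which the \emph{whole} curve is semi-stable.

Write $X\subset\PP(V)$ and let $T\subset G$ be a maximal torus.
Theorem \ref{thm:main} provides a family of twisted nodal curves over a
smooth projective base $Z$, a $T$-bundle $P_T$ on it, and a class $\zeta$,
such that
\[
GW^{g,k}_{\hat X,\hat A}(\hat\alpha)
=\int_{[\Mb(\bar X/Z,A)]^\vir}\mathrm{ev}^*\alpha\cup\zeta,
\qquad \bar X=P_T\times_TX .
\]
The integral runs over all stable sections of $\bar X$, with no
semi-stability condition. The class $\zeta$ is a polynomial over $H^*(Z)$ in
tautological divisor classes built from $\cO_X(1)$. The family and the
polynomial depend only on $G,V,g,k$ and the degree of $\hat A$, and
\emph{not on $X$}. There are no correction terms and no change of variables.

The comparisons found since \cite{Ha} are of a different kind. Gaio and
Salamon \cite{GS} treat monotone quotients. Woodward \cite{Wo} removes
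monotonicity by means of a non-linear quantum Kirwan map, for a fixed or
rational domain. The approach by shift operators \cite{PT,Ir,Go} concerns
genus zero. Quasimap wall-crossing \cite{CKM,Zh} holds in all genera for
quotients of affine varieties, and exchanges one compactification of the
space of curves in the quotient for another. For a circle action and varying
nodal curves, spaces of bundles with sections were constructed by Mundet and
Tian \cite{MuT} and by Frenkel, Teleman and Tolland \cite{FTT}. The latter
authors expect the invariants of the quotient to be recoverable from such
spaces. I know of no earlier formula which does this over $\Mb_{g,k}$.

Section \ref{s:prelim} fixes the notation and recalls two facts from
invariant theory. The slice is then built in three stages.
Section \ref{s:res} uses the instability of resultants to exclude isolated
unstable points of a section. Section \ref{s:bundles} excludes unstable
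components by prescribing the values of the section at many points.
Section \ref{s:nodes} extends the bundles across the nodes in such a way
that the two devices can be used together. The comparison theorem is proved
in Section \ref{s:comp}. Finally, Section \ref{s:graphs} turns it into a
universal sum over graphs, involving the equivariant GW classes of $X$ modulo
a finite subgroup of $T$ and genus zero invariants of Seidel type.

\section{Preliminaries}\label{s:prelim}

Homology, cohomology and Chow groups have rational coefficients. Thus an
invariant in a class $\hat A$ is the sum over the integral classes above it.
Fix $G\supset T$, a faithful $G$-module $V$ of dimension $n$, and integers
$g,k,d\ge0$ with $2g-2+k>0$. The space $\PP(V)$ parameterizes
one-dimensional quotients. Its stable points with trivial stabilizer form a
principal bundle $\PP(V)^\circ\to\hat\PP^\circ$ over an open subset of
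$\PP(V)\invq G$.

A smooth invariant subvariety $X\subset\PP(V)$ is \emph{admissible} if $G$
acts freely on $X^\sst$. Then $\hat X\subset\hat\PP^\circ$. The Kirwan map
$H^*_G(X)\to H^*(\hat X)$, written $\alpha\mapsto\hat\alpha$, is surjective
\cite{K1}. Hence a class $\hat A\in H_2(\hat X)$ is determined by its image
$A\in H_2^G(X)$. Its degree is $c_1^G(\cO(1))\cdot A$.

An \emph{alteration} is a generically finite surjection from a smooth
projective variety. A rational map to a proper Deligne--Mumford stack becomes
a morphism after an alteration of its source. I shall often alter a base and
pull back all data without renaming them. Euler classes of bundles with a
given section are localized on the zero scheme. Like virtual pull-backs, they
commute with proper push-forward and flat pull-back \cite{Ma}.

\subsection{Stable sections}
Twisted curves \cite{AV} are stacky only at their nodes, except in
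Section \ref{s:graphs}. A \emph{contraction} is a representable morphism
$c$ of marked twisted curves with $Rc_*\cO=\cO$; it contracts rational trees.

\begin{definition}
Let $\cD\to Z$ be a family of marked twisted curves over a smooth base, let
$P$ be a $G$-bundle on $\cD$, and put $X_P=P\times_GX$. A \emph{stable
section} is a twisted stable map $u:C'\to X_P$ whose projection is a
contraction onto a fibre of $\cD$. The stack of stable sections of class
$A\in H^G_2(X)$ is denoted $\Mb(X_P/Z,A)$.
\end{definition}

This stack is proper over $Z$, being the inverse image of $Z$ under the
morphism from stable maps to $X_P$ to stable maps to $\cD$. It maps to the
stack $\fM_\cD$ of contractions onto fibres of $\cD$. Above a node with
smoothing parameter $\tau$, a contraction has a chain of nodes whose
parameters satisfy
\begin{equation}\label{eq:chain}
\textstyle\prod_j\tau_j=\tau,
\end{equation}
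and its other nodes are smoothed freely (cf.\ \cite{Be,Ol}). Therefore
$\fM_\cD\to Z$ is flat and isomorphisms are dense in its fibres. The
virtual class is the virtual pull-back of $[\fM_\cD]$ for the obstruction
theory $R\pi_*u^*T_{X_P/\cD}$, as in \cite{FTT,Wo}. Here $\pi$ is the
universal curve.

Evaluation at a marking takes values in $[X/G]$, so classes in $H^*_G(X)$
can be inserted. I write $L=u^*\cO(1)$. It is a quotient of the vector bundle
$V_P$.

\subsection{Filtrations}
Filtrations are decreasing and indexed by $\mathbb Q$. Put
$\wt F=\sum t\dim\gr^t_F$, and let $\|F\|$ be the largest absolute value of
a jump. For a filtration of a vector bundle on a curve put also
$\deg F=\sum t\deg\gr^t_F$. Let $R$ be a $GL_n$-module and $U$ a filtered
space of dimension $n$. The associated space $R(U)$ is filtered, and for
$\sigma\in\PP(R(U))$ one sets
\[
\mu(\sigma,F)=\max\{t:\sigma(F^tR(U))\neq0\}.
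\]
By the Hilbert--Mumford criterion, $\sigma$ is semi-stable exactly when
$\mu(\sigma,F)\ge0$ for all $F$. If $\sigma$ is stable, then
$\mu(\sigma,F)\geq\varepsilon\|F\|$ with $\varepsilon>0$ depending only on
$R$, since only finitely many weight polytopes occur.

\begin{lemma}\label{lm:kempf}
There are $\varepsilon_R,\lambda_R>0$ with the following property. Let $U$
be a bundle of rank $n$ on a smooth connected projective curve, and $\sigma$
a section of $\PP(R(U))$. Then $U$ has a filtration $K$ by subbundles with
\[
\|K\|\le\lambda_R,\qquad\deg K\ge-\deg\sigma^*\cO(1).
\]
It satisfies $\|K\|=0$ if $\sigma$ is generically semi-stable, and otherwise
$\mu(\sigma(p),K_p)\le-\varepsilon_R$ at every point $p$.
\end{lemma}

\begin{proof}
In the first case an invariant polynomial gives a non-zero section of a
positive power of $\sigma^*\cO(1)$. In the second, take Kempf's optimal
filtration at the generic point. It is defined over the function field
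\cite{Ke}, so it extends by subbundles. Normalize it so that
$\mu:=\mu(\sigma,K)=-\sum t^2\rk\gr^t_K$. Its type then belongs to a finite
set depending on $R$. Moreover, the induced point of $\PP(\gr^\mu R(U))$ is
semi-stable for $\prod GL(\gr^t_K)$, once the linearization is twisted by
$\bigotimes(\det\gr^t_K)^t$; see \cite{RR} and \cite[\S12]{K1}. An invariant
now gives a non-zero section of a power of
$\sigma^*\cO(1)\otimes\bigotimes(\det\gr^t_K)^t$. Finally, $\mu$ can only
decrease under specialization.
\end{proof}

The next statement follows from Kirwan's partial desingularization \cite{K2},
applied to an ambient projective space.

\begin{lemma}\label{lm:kirwan}
Let a reductive group $H$ act on a polarized projective variety $Y$. Then
$[Y^{\rm s}/H]$ is dense and open in a proper Deligne--Mumford stack which
maps to $[Y^\sst/H]$, extending the inclusion.
\end{lemma}

\section{Semi-stable resultants}\label{s:res}

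In Section \ref{s:nodes} we shall meet an integer $r$ which depends only on
$G$ and $V$. Fix a multiple $b\ge2$ of $r$ such that
$I=(\mathrm{Sym}^bV)^G$ has no base point on $\PP(V)^\sst$ and embeds
$\PP(V)\invq G$ in $\PP(I)$. Put $\cK=\Mb_{g,k}(\PP(I),bd)$. We may assume
$\cK\ne\emptyset$, for otherwise there are no invariants to compute.

Fix a very ample line bundle $\Lambda$ on the coarse space of $\Mb_{g,k+1}$.
On a prestable $k$-pointed curve $C$ it induces a line bundle, again written
$\Lambda$, which has positive degree on the components surviving in the
stabilization. Set
\[
J=I\otimes H^0(\Mb_{g,k+1},\Lambda),\qquad d'=bd+\deg_C\Lambda .
\]
Let $W_0$ be a vector space of dimension $w_0>(g+1)d'$, and put $e=w_0+g-1$.

Consider on a nodal curve a line bundle $N$ of degree $e$ generated by $W_0$,
and a line bundle $M$ of degree $d'$ with a linear map $J\to H^0(M)$. If
$\ell\in W_0$ has finitely many zeros and $f\in J$, the norm of $f$ along the
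zero scheme of $\ell$ is an element $\Psi(\ell,f)$ of the Deligne pairing
$\langle N,M\rangle$ \cite{De}. This \emph{resultant} is a polynomial of
degree $e$ in $f$. If $f$ is non-zero on each component of positive
$N$-degree, Weil reciprocity gives
\begin{equation}\label{eq:res}
\Psi(\ell,f)=\mathrm{const}\cdot\prod_p\ell(p)^{\ord_pf}
\prod_\Gamma\ell(\Gamma)^{\deg M|_\Gamma},\qquad\mathrm{const}\ne0 .
\end{equation}
Here $p$ runs over the points of the normalized components of positive
$N$-degree, and $\Gamma$ over the components of $N$-degree zero. The linear
forms $\ell(p)$ and $\ell(\Gamma)$ are given by the images in $\PP(W_0)$.

If $J$ generates $M$, then $\Psi$ defines a point of the space $|R_0|$ of
lines in
\[
R_0=\mathrm{Sym}^{d'}W_0^*\otimes\mathrm{Sym}^eJ^*,
\]
on which $SL(W_0)$ acts.

\begin{lemma}\label{lm:res}
{\rm(i)} An element of $R_0$ divisible by a linear form in $\ell$ is unstable.

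Now let $C\to\PP(I)$ be a prestable $k$-pointed map of genus $g$ and degree
$bd$, let $M=\cO(1)\otimes\Lambda$, and let $N$ be as above.

{\rm(ii)} If $\Psi$ is semi-stable, then $H^1(N)=0$ and $W_0\cong H^0(N)$.
No non-zero $\ell\in W_0$ vanishes on all the components of positive
$M$-degree, and $N$ has positive degree on each of them.

{\rm(iii)} If $C$ is smooth and $W_0\cong H^0(N)$, then $\Psi$ is stable.
\end{lemma}

\begin{proof}
Suppose that a form vanishes to order $\nu$ along $W_1\times J$, where
$W_1\subset W_0$ has codimension $c$. Take the one-parameter subgroup with
weight $w_0-c$ on $W_1^\perp$ and weight $-c$ on a complement. Every
monomial of the form has weight at least $\nu w_0-cd'$. Semi-stability
therefore implies
\begin{equation}\label{eq:nu}
\nu w_0\le cd'.
\end{equation}
The case $\nu=c=1$ gives (i), and by \eqref{eq:res} also the last claim of
(ii). If $W_1$ consists of the elements vanishing on all components of
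positive $M$-degree, then $\nu=d'$, so $W_1=0$.

If $H^1(N)\ne0$, there is a non-zero map $N\to\omega_C$. Since $N$ is
globally generated, this map is non-zero on a component surviving in the
stabilization, and $M$ has positive degree there. The kernel of
$W_0\to H^0(\omega_C)$ then has $c\le g$ and $\nu\ge1$, contradicting
\eqref{eq:nu}. So $h^0(N)=w_0$, which proves (ii).

In case (iii), $\Psi(\ell,\cdot)\ne0$ for every $\ell\ne0$. Thus $\Psi$
contains the $d'$-th power of every coordinate in every basis, and is stable.
\end{proof}

Apply Lemma \ref{lm:kirwan} to $|R_0|$ and let $\Sigma$ be an alteration of
the resulting stack. It carries a bundle $\cW_0$ of rank $w_0$ with trivial
determinant, and a line subbundle $\psi\subset R_0(\cW_0)$ which is
everywhere semi-stable. Put $\gamma=-c_1(\psi)$.

Let $S^\circ$ be the stack of $k$-pointed stable maps of genus $g$ and degree
$e$ to the fibres of $\PP(\cW_0)\to\Sigma$ such that the pull-back $N$ of
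$\cO(1)$ has $H^1(N)=0$ and $\cW_0\cong H^0(N)$. It is irreducible, and smooth
over $\Sigma\times\fM_{g,k}$, where $\fM_{g,k}$ is the stack of prestable
curves. Let $S$ be any alteration of its closure in the stack of stable maps,
with universal curve $\cC\to S$.

For admissible $X$ and $\hat A$ of degree $d$, let $\cH$ be the scheme of
maps of class $\hat A$ from the fibres of $\cC$ to $\hat X$. It has the usual
virtual class relative to $S$. The resultant for $M=L^b\otimes\Lambda$ gives
a section of
\[
\cE_0=\bigl(R_0(\cW_0)/\psi\bigr)\otimes\langle N,M\rangle,
\]
whose zero scheme I denote $\cH_\psi$.

\begin{proposition}\label{prop:outer}
The scheme $\cH_\psi$ is proper. Under stabilization,
$\gamma^ge(\cE_0)\cap[\cH]^\vir$ pushes forward to
$c_0[\Mb_{g,k}(\hat X,\hat A)]^\vir$, where $c_0>0$ is independent of $X$
and $\hat A$.
\end{proposition}

\begin{proof}
By Lemma \ref{lm:res}(ii), $\cH_\psi$ lies over $S^\circ$. At the cost of
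the degree of the alteration, we may replace $S$ by $S^\circ$. Define $\cH'$
and $\cH'_\psi$ in the same way, using maps of degree $bd$ to $\PP(I)$. By
the same lemma, $\cH'_\psi$ is the closed locus $[\Psi]=\psi$ in the stack of
stable maps to the fibres of $\PP(\cW_0)\times\PP(I)\to\Sigma$. Hence it is
proper.

The morphism $\cH'\to\cK$ is a smooth morphism followed by the stabilization
of prestable maps. It is therefore flat, of relative dimension
$\dim|R_0|+g$. We have $\cH=\cH'\times_\cK\Mb_{g,k}(\hat X,\hat A)$, and
$[\cH]^\vir$ is the flat pull-back of the virtual class, since contracting
rational components does not change the obstruction theory \cite{Be,Co}.

Now compose flat pull-back, the operator $\gamma^ge(\cE_0)$, and push-forward
from $\cH'_\psi$. This is an operational class of degree zero on $\cK$. On a
smooth variety mapping to $\cK$ it multiplies the fundamental class by a
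number, which can be computed at any point. As $\cK$ is connected \cite{KP},
the operational class is a constant $c_0$.

We compute $c_0$ at a map with smooth domain $C_0$. For a point of
$\cH'_\psi$ above it, $W_0$ injects into $H^0(C_0,N)$. This forces $N$ to
have degree $e$ on $C_0$, so there are no other components. By
Lemma \ref{lm:res}(iii), the resultant maps $\Pic^eC_0$ to
$[|R_0|^{\rm s}/PGL(W_0)]$, and our fibre is the base change of $\Sigma$
under this map. So $c_0$ is a positive multiple of the $g$-th power of
\[
c_1\langle N,M\rangle-\frac{d'}{w_0}\,c_1(\pi_*N)=\frac{d'}{w_0}\,\theta
\]
on $\Pic^eC_0$, where $\theta$ is the theta divisor. Thus $c_0>0$.
\end{proof}

\section{Bundles with prescribed values}\label{s:bundles}

We next construct a complete family of bundles over $S$, together with
values for a section at many points. The estimates are of the kind used for
decorated bundles and Mundet stability (see \cite{GSW}). Let $\cO(1)$ be very
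ample on $\cC$, of degree $\delta$ on a fibre $C$ and $\delta_v$ on its
component $C_v$. Let $n_0$ bound the number of nodes of a fibre.

\begin{lemma}\label{lm:points}
There is a constant $c$ with the following property. For each multiple $m$
of $\delta$, after altering $S$, there are sections $p_1,\dots,p_m$ of $\cC$
such that at most $c$ of them pass through any point, and the number lying on
any $C_v$ differs from $m\delta_v/\delta$ by at most $c$. They are
generically distinct from each other and from the $k$ markings.
\end{lemma}

\begin{proof}
Take $m/\delta$ general members of $|\cO(1)|$. Passing through a given point
is a proper closed condition on a member, and so is failing to meet a given
fibre transversally in smooth points. By a dimension count, at most
$\dim\cC$ of our members satisfy any one of these conditions. Alter $S$ until
the points cut on the generic fibre extend to sections.
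\end{proof}

The variety $GL(V)/G$ is affine. Let $Q\ni1$ be a finite-dimensional
submodule generating its coordinate ring, and $\mathsf F\subset\PP(Q)$ its
closure. Call a point of $\mathsf F$ \emph{finite} if it lies in $GL(V)/G$.
These are exactly the semi-stable points, because every invariant form
restricts to a multiple of a power of $1$. A $G$-bundle $P$ is the same as a
bundle $U=V_P$ with an everywhere finite section $q$ of $\mathsf F(U)$.

Choose an integer $a$ with $a\varepsilon_Q>2\delta(\lambda_Q+1)$. Take it so
large that $(q,y)\in\mathsf F\times\PP(V)$ is $GL(V)$-stable for $\cO(a,1)$
whenever $q$ is finite and $y$ is stable for the corresponding conjugate of
$G$. This is possible because, for large $a$, each element of $I$ extends to
an invariant section of $\cO(ab,b)$ vanishing at infinity. Then choose
$\kappa$ such that $Q\otimes\det^\kappa$ and
$\mathrm{Sym}^aQ\otimes V\otimes\det^{\kappa-1}$ are polynomial
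representations.

Maps of degree $d$ from the fibres of $\cC$ to the quasi-projective variety
$\hat\PP^\circ$ form a bounded family. So the $G$-bundles they define lie in
a quasi-compact open substack $\fB$ of the stack of $G$-bundles on $\cC/S$.
It is smooth over $S$. Let $\cU\to\fB$ parameterize in addition points $y_i$
of $P\times_G\PP(V)^\circ$ above $p_i$, for $1\le i\le m$. I treat one
connected component of $\cU$ at a time.

We shall take $l$ large, and then $m$ large with respect to $l$.
\emph{From now on $c$ stands for constants independent of $l$ and $m$, and
$c(l)$ for constants independent of $m$.} Let $W$ be a vector space of
dimension
\[
w=\chi(V_P(l))=nl\delta+O(1).
\]
Let $Y$ be the projective variety of tuples $\mathbf y=(p,E,q,y)$, where
$p\in\cC$, the space $E$ is a quotient of $W$ of dimension $n$, and
$q\in\mathsf F(U)$, $y\in\PP(U)$ for $U=E\otimes\cO(-l)_p$. Polarize it by
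\[
\cO(a,1)\otimes(\det E)^\kappa\otimes(\det W)^{-\kappa n/w},
\]
twisted by a sufficiently ample bundle from $\cC$. A filtration $F$ of $W$
has an image $F_E$ in $E$. Put
\[
\phi(\mathbf y,F)=\kappa\wt F_E+a\mu(q,F_E)+\mu(y,F_E).
\]
By the choice of $\kappa$, the quantity $\phi-\wt F_E$ is monotone in $F_E$
with respect to inclusion. A point of $Y^m$ is $GL(W)$-semi-stable exactly
when
\begin{equation}\label{eq:ss}
\frac1m\sum_i\phi(\mathbf y_i,F)\ge\frac{\kappa n}{w}\wt F
\qquad\text{for all }F .
\end{equation}

For large $l$, the bundle $E=V_P(l)$ is globally generated with $H^1(E)=0$
throughout $\fB$. A point of $\cU$ and an isomorphism $W\cong H^0(E)$ then
define a point of $Y^m$.

\begin{lemma}\label{lm:stable}
This point is stable.
\end{lemma}

\begin{proof}
Let $\|F\|>0$ and let $F_v$ be the induced filtration at the generic point of
$C_v$. Put $\lambda=\max_v\|F_v\|$ and $\lambda'=\|F\|-\lambda$. For
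$t>\lambda$ we have $F^t=0$. If $\lambda'>0$, it follows that $F^t\neq W$ for
$-\lambda-\lambda'<t<-\lambda$. Since $\fB$ is bounded,
\[
\dim F^t\le l\sum_v\delta_v\rk F^t_v+c .
\]
Inserting these facts in $\wt F=\int(\dim F^t-w\mathbf 1_{t<0})\,dt$ gives
\[
\frac nw\wt F\le\sum_v\frac{\delta_v}\delta\wt F_v
+\frac{c\lambda}l-\frac{n\lambda'}w .
\]
The rank of the image of $F^t$ in $E_p$ differs from the generic rank at no
more than $c(l)$ points $p$. Each $(q(p_i),y_i)$ is stable. By
Lemma \ref{lm:points},
\[
\frac1m\sum_i\phi(\mathbf y_i,F)\ge
\kappa\sum_v\frac{\delta_v}\delta\wt F_v
+\frac{\varepsilon\lambda}{2\delta}-\frac{c(l)}m(\lambda+\lambda'),
\]
with $\varepsilon>0$ independent of $l$ and $m$. So \eqref{eq:ss} is strict.
\end{proof}

In particular $\cU$ is a Deligne--Mumford stack. Take a variety which is
generically finite and dominant over it, and compactify. By
Lemma \ref{lm:kirwan} and the properness of stable maps, an alteration gives
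a smooth projective $Z\to S$ with the following data, extending those which
come from $\cU$:
\begin{itemize}
\item a bundle $\cW$ of rank $w$, and an everywhere semi-stable section
$(\mathbf y_i)_i=(p_i,E_i,q_i,y_i)_i$ of the associated $Y^m$-bundle;
\item a contraction $\hat\cC\to\cC$ over $Z$, a quotient bundle $E$ of $\cW$
on $\hat\cC$, and a section $q$ of $\mathsf F(U)$, where $U=E(-l)$, which
together form a family of stable maps.
\end{itemize}
On each fibre $\chi(E)=w$ and $\deg q^*\cO(1)=0$, and $(p_i,E_i,q_i)$ lies on
the image of the stable map. Let $Z^\circ$ be the open set where
$\hat\cC=\cC$ and the data define a point of $\cU$.

Fix $z\in Z$, with fibres $\hat C\to C$ and $W=\cW_z$. The normalization
$\tilde C$ of $C$ maps to $\hat C$. Call $i$ \emph{ordinary} if $p_i$ is a
smooth point of $C$ over which $\hat C\to C$ is an isomorphism. The stable
maps have degree at most $c(l)$, so all but $c(l)$ indices are ordinary. In
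particular each $C_v$ carries at least $m/2\delta$ ordinary indices.

\begin{proposition}\label{prop:inner}
{\rm(i)} $W\cong H^0(\hat C,E)$, and this space injects into
$H^0(\tilde C,E)$.

{\rm(ii)} The section $q$ is finite at the generic point of each $C_v$.

{\rm(iii)} Let $\sigma$ be a section of $\PP(U)$ over $\tilde C$ such that
\[
\deg\sigma^*\cO(1)+\#\{p_i: i\text{ ordinary},\ \sigma(p_i)\ne y_i\}
\le d+(2n+3)n_0 .
\]
Then $\sigma$ is $G$-semi-stable at the generic point of each $C_v$.

{\rm(iv)} The morphism $Z^\circ\to\cU$ is proper.
\end{proposition}

\begin{proof}
(i) Give weight $1$ to the kernel of $W\to H^0(\tilde C,E)$ and weight $0$
to the quotient. Then $\phi=0$ at ordinary indices. If the kernel were
non-zero, \eqref{eq:ss} would give $c(l)/m\ge\kappa n/w$, which is false for
large $m$.

If $H^1(E)\ne0$, there is a map $E\to\omega_{\hat C}$ which is non-zero on
some $C_v$. Give weight $0$ to the kernel of $W\to H^0(\omega_{\hat C})$ and
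weight $-1$ to the quotient. By monotonicity $\phi\le\wt F_E\le0$ at all
indices, and $\phi\le-1$ at ordinary indices on $C_v$. Then \eqref{eq:ss}
gives $1/2\delta\le\kappa ng/w$, which is false for large $l$. This proves (i).

Thus no section of $E$ is supported on a contracted tree. Consequently $E$ is
trivial on the trees over smooth points, and has degree at most $n$ on the
tree over a node. It follows that $W$ has codimension at most $2nn_0$ in
$H^0(\tilde C,E)$. Moreover $q^*\cO(1)\otimes(\det E)^\kappa$ is globally
generated on the trees, so $q^*\cO(1)$ has degree at most $\kappa nn_0$ on
$\tilde C$.

Now let $K=(K_v)$ be a filtration of $U|_{\tilde C}$ by subbundles with
$\|K\|\le c$ and $\deg K\ge-c$. Put $F^t=W\cap H^0(\tilde C,K^t(l))$. The
codimension bound and Riemann--Roch give
\[
\wt F\ge l\sum_v\delta_v\wt K_v+\deg K-c .
\]
At an ordinary index, $F_E$ is contained in $K_{p_i}$. We apply monotonicity
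in \eqref{eq:ss} and cancel $\kappa\sum_v(\delta_v/\delta)\wt K_v$ from both
sides. The result is
\begin{equation}\label{eq:energy}
\frac1m\sum_{i\text{ ordinary}}\bigl(a\mu(q_i,K_{p_i})+\mu(y_i,K_{p_i})\bigr)
\ge-\frac cl-\frac{c(l)}m .
\end{equation}

(ii) Apply Lemma \ref{lm:kempf} to $q$ on every component of $\tilde C$. If
(ii) fails, the left side of \eqref{eq:energy} is at most
$-a\varepsilon_Q/2\delta+\lambda_Q<-1$, a contradiction.

(iii) Since $E$ is globally generated, $\deg\sigma^*\cO(1)\ge-l\delta$. So
$\sigma(p_i)=y_i$ for all but $c(l)$ indices. Apply Lemma \ref{lm:kempf} to
$(q,\sigma)$ and $R=\mathrm{Sym}^aQ\otimes V$. The degree of this section is
at most $c$. If $\sigma$ is generically $G$-unstable on $C_v$, then
$(q,\sigma)$ is $GL(V)$-unstable there. The left side of \eqref{eq:energy} is
then at most $-\varepsilon_R/2\delta+c(l)/m$, again a contradiction.

(iv) Take a discrete valuation ring mapping to $\cU$, with a lift of its
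generic point to $Z^\circ$. The lift extends to $Z$. We obtain two lattices
in the generic fibre of $\cW$, one from $\cU$ and one from $Z$. The reduction
of $(\mathbf y_i)$ is stable for the first, by Lemma \ref{lm:stable}, and
semi-stable for the second. The GIT quotient is separated, the stable locus
is saturated, and the action on it is proper. Hence the lattices coincide.
The two families of stable maps and of points $y_i$ then coincide as well, so
the limit lies in $Z^\circ$.
\end{proof}

\section{Extending the bundle across the nodes}\label{s:nodes}

So far we have a $G$-bundle only away from the nodes. The choice of its
extension matters. If a rational chain is inserted at a node, a section may
have negative degree on it, and this could produce a pole in \eqref{eq:res}.
We begin with the local form of $E$, familiar for Gieseker bundles \cite{NS}.

\begin{lemma}\label{lm:local}
The pair $(U,q)$ descends to a $G$-bundle on the complement of the nodes of
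$\cC\to Z$. \'Etale locally at a node $xx'=t$ over $z$, the bundle $U$ on
$\hat\cC$ is the direct sum of the inverse images of ideals $(x,t_i)$,
$1\le i\le n$. Here $t_i$ divides $t$, and either $t_i=1$ or both $t_i$ and
$t/t_i$ vanish at $z$.
\end{lemma}

\begin{proof}
The bundle descends because it is trivial on the trees over smooth points.
By Proposition \ref{prop:inner}(ii), $q$ is finite in codimension one. It is
therefore finite away from the nodes, since $GL(V)/G$ is affine.

Let $\Gamma$ be the tree over a node. The bundle $E$ is trivial off the chain
joining the two branches. On that chain it splits into line bundles
\cite{MT2}. They are globally generated, and have total degree at most one by
Proposition \ref{prop:inner}(i). A summand of degree one is the restriction
of the inverse image of $(x,t_i)$, where $t_i$ is the product of the
smoothing parameters of the nodes preceding its component of degree one.
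Since $H^1(\Gamma,\End E)=0$, the isomorphism extends to a neighbourhood of
$\Gamma$.
\end{proof}

We now replace these chains by others, on which the holonomy of the bundle
varies very little. Twisted chains indexed by fans or alcoves appear in the
work of Martens and Thaddeus \cite{MT1} and of Solis \cite{So}. Here the
subdivision is adapted to the weights of $V$.

\begin{proposition}\label{prop:bridge}
After an alteration of $Z$ there is a family of twisted curves
$\cC^\natural\to\cC$, with projective coarse space, which replaces each node
by a chain of at most $2n+1$ rational curves. The $G$-bundle extends to a
bundle $P$ on $\cC^\natural$ with the following properties.

{\rm(i)} Stabilizers act faithfully on $P$, and their orders divide an
integer $r=r(G,V)$.

{\rm(ii)} On each chain $\Gamma$ one has $H^1(\Gamma,\End V_P)=0$, and $V_P$
is a sum of line bundles of degree at least $-1$ on every component.

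{\rm(iii)} On a branch of $C$ at a node, the generators of corresponding
summands of $V_P$ and $U$ differ by a power of the local coordinate with
exponent in $[-1,1]$.

{\rm(iv)} If all $t_i=1$ at a node, then near it $P$ is pulled back from $\cC$.
\end{proposition}

\begin{proof}
\emph{Paths.} Let $\mathcal X\subset\mathbb Z^n$ be the set of weights of the
$GL(V)$-modules $V$, $\End V$ and $Q$. Cut $\mathbb R^n$ by the hyperplanes
$\chi\in\mathbb Z$, for $\chi\in\mathcal X$, and take the barycentric
subdivision. This triangulation is invariant under $\mathbb Z^n$,
permutations and $-1$. Let $r$ be a common denominator of its vertices.

Given $\rho>0$ and $\xi\in\mathbb R^n$, write $\xi=\sum_0^nb_j\xi^{(j)}$ in
barycentric coordinates, where $\xi^{(j)}$ is the barycentre of a cell of
dimension $j$. Let $\varphi:[0,\rho]\to\mathbb R^n$ start at $0$ and have the
successive slopes
\[
(\xi_1,\dots,\xi_{2n+2})=(\xi^{(0)},\dots,\xi^{(n)},\xi^{(n)},\dots,\xi^{(0)}),
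\]
each occurrence of $\xi^{(j)}$ lasting a time $b_j\rho/2$. The path depends
only on $(\rho,\xi)$ and ends at $\rho\xi$. For each $\chi\in\mathcal X$, all
slopes of $\chi\circ\varphi$ lie between two consecutive integers.

\emph{The base.} Arrange that the singular fibres lie over a simple normal
crossing divisor $D\subset Z$. Near a node, $t$ and the $t_i$ are monomials
in the equations of $D$, up to units. A component of $D$ with valuation $v$
and $\rho=v(t)>0$ defines a point $\xi=(v(t_i)/\rho)_i\in[0,1]^n$, and hence
a path.

Finitely many charts cover the nodes, so the walls of the triangulation
define finitely many rational hyperplanes in the cones of $(Z,D)$. Make a
toroidal modification subdividing the cones along them. Then, for each node
over $z$, the points $\xi$ of all components through $z$ lie in one simplex
of the unit cube. Let $r_j$ be the order of $\xi_j$ modulo $\mathbb Z^n$.
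After a Kawamata covering \cite{Ka}, the $j$-th segment of each path has
length in $r_j\mathbb Z$. These lengths define monomials $\tau_j$ such that,
up to units,
\[
t=\prod_j\tau_j^{r_j},\qquad t_i=\prod_j\tau_j^{r_j\xi_{j,i}} .
\]

\emph{The local model.} Put $\theta_j=\prod_{j'\le j}\tau_{j'}^{r_{j'}}$ and
blow up $\prod_j(x,x',\theta_j,t/\theta_j)$. As the sequence $(\tau_j)$ is
symmetric, this gives the standard chain, with charts
$x_jx_j'=\tau_j^{r_j}$, where $x_j=x/\theta_{j-1}$ and $x'_j=\theta_j/x$.
Replace the $j$-th chart by
\[
\bigl[\{\tilde x\tilde x'=\tau_j\}/\mu_{r_j}\bigr],
\qquad \tilde x^{r_j}=x_j,\quad \tilde x'^{\,r_j}=x'_j .
\]
Extend the $i$-th summand of $U$ over this chart by the generator
\[
\tilde x^{\,r_j\xi_{j,i}}\prod_{j'<j}\tau_{j'}^{r_{j'}\xi_{j',i}} .
\]
The generators agree up to units on overlaps. They equal $1$ on $\{x\ne0\}$
and $t_i$ on $\{x'\ne0\}$, again up to units. Along a vertical divisor on
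which $v(x)=s$, the $i$-th generator has valuation $\varphi_i(s)$.

\emph{A maximum principle.} Let $f=\sum f_\nu x^\nu$ be a function near the
node which is regular off $t=0$. Its valuation along such a divisor is
\[
v_s(f)=\min_\nu\bigl(v(f_\nu)+\nu s\bigr),
\]
a concave function of $s$ with integer slopes. Let $\vartheta$ be piecewise
linear with slopes between two consecutive integers. Then
$v_s(f)-\vartheta(s)$ is first non-decreasing and afterwards non-increasing.
So if it is non-negative at $s=0$ and $s=\rho$, it is non-negative
throughout.

The local model is normal, so regularity can be tested along divisors. Apply
the principle to the weight components of the tensor $q$, with
$\vartheta=-\chi\circ\varphi$. It shows that $q$ extends regularly. By
density it stays in the closed orbit $GL(V)/G$, and so defines a $G$-bundle.

\emph{Gluing.} The classes $v(t_i)\bmod\rho$ are determined by $U$, by the
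Krull--Schmidt theorem for reflexive modules on the transversal surface
singularity. Two charts therefore give the same paths, up to a permutation,
the addition of an integer slope, and reversal if the branches are exchanged.
So the twisted curves glue. The maximum principle, with $\chi$ a weight of
$\End V$, shows that the transition matrices of $U$ and their inverses are
regular. So the bundles glue.

\emph{The properties.} Claims (i), (iii) and (iv) are visible from the
generators. Number the nodes of a chain consecutively, and consider a line
bundle generated by $x^{\beta_j}$ at the $j$-th node. On the component
between nodes $j$ and $j+1$ it has degree $\beta_j-\beta_{j+1}$. There $H^0$
is spanned by the $x^\nu$ with $\beta_{j+1}\le\nu\le\beta_j$, and $H^1$ by
those with $\beta_j<\nu<\beta_{j+1}$. This gives the bound on degrees.

For a summand of $\End V_P$, all $\beta_j$ lie in an interval
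$[\nu_0,\nu_0+1]$ with $\nu_0\in\mathbb Z$. So $H^1$ vanishes on each
component. An inner node imposes a gluing condition only if $\beta_j$ is an
integer. The monomial $x^{\beta_j}$ is then regular on the preceding
component if $\beta_j=\nu_0$, and on the following one if $\beta_j=\nu_0+1$.
The gluing conditions thus form a triangular system and are independent,
which proves (ii).
\end{proof}

The next proposition is the purpose of this construction. Let $X$ be
admissible, and let $u:C'\to X_P$ lift a contraction $C'\to\cC^\natural_z$.
Suppose that $u$ is semi-stable at the generic point of each component of
$C=\cC_z$. For $p\in C$ let $\Gamma_p\subset C'$ be its inverse image. Put
\[
\epsilon_p=b\deg L|_{\Gamma_p}+\sum_{\text{branches of $C$ at $p$}}\ord f(u),
\]
where $f\in I$ is general and orders are measured on $C$.

\begin{proposition}\label{prop:positive}
One has $\epsilon_p\ge0$. If $\epsilon_p=0$, then all $t_i=1$ in case $p$ is
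a node, and $u$ is constant on $\Gamma_p$ with a semi-stable value.
\end{proposition}

\begin{proof}
The idea is that $u$ can be smoothed near $p$ as a section of $\PP(V_P)$. By
\eqref{eq:chain}, there is a formal arc in $\fM_{\cC^\natural}$ through our
contraction whose generic curve is smooth. Let $O$ be the complete local ring
at $p$ of the normal surface induced by $\cC$ over this arc. Let
$\cN\to\Spec O$ be the modification induced by the family of domains, and
$\cN_0$ its special fibre over the arc. Thus $\cN_0$ consists of $\Gamma_p$
and the formal branches.

By Proposition \ref{prop:bridge}(ii), $H^1(\cN_0,\End V_P)=0$. Since $L$ is
a quotient of $V_P$, also $H^1(\cN_0,V_P^\vee\otimes L)=0$. The fibres of
$\cN\to\Spec O$ have dimension at most one, so $L$ extends to $\cN$.
Nakayama's lemma gives $H^1(\cN,V_P^\vee\otimes L)=0$. Hence $u$ extends to a
surjection $V_P\to L$ on $\cN$.

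Intersect the divisor of $f(u)$ on $\cN$ with $\cN_0$. The result is
$\epsilon_p$. The part supported on $\Gamma_p$ contributes zero, since
$\cN_0$ is principal. So $\epsilon_p$ is the degree of the horizontal part,
and is non-negative.

If $\epsilon_p=0$, then $f(u)$ has no zero on $\Spec O\setminus\{p\}$. The
induced map to the affine quotient $\{f\ne0\}\invq G$ extends to $\Spec O$ by
normality. It sends $p$ into the closed subvariety $\hat X$, because it does
so with the punctured branches. Thus $\Spec O$ maps to $\hat\PP^\circ$, and
on the punctured spectrum $P$ is the pull-back of $\PP(V)^\circ$. In
particular $P$ is trivial there.

If $p$ is a node, each reflexive ideal $(x,t_i)O$ is therefore free. Its
class in $\mathrm{Cl}(O)=\mathbb Z/v(t)$ is $v(t_i)$, so $t_i=1$ by
Lemma \ref{lm:local}. In all cases $P$ is now pulled back from $C$ near $p$.
Then $u$ maps $\Gamma_p$ to a single copy of $X$, and every term of
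$\epsilon_p$ is non-negative. All of them must vanish.
\end{proof}

\section{Comparison of invariants}\label{s:comp}

For $\eta\in H^*(\Mb_{g,k})$ write
\[
GW^{g,k}_{\hat X,\hat A}(\hat\alpha;\eta)
=\int_{[\Mb_{g,k}(\hat X,\hat A)]^\vir}\mathrm{ev}^*\hat\alpha\cup\eta .
\]
Suppose that $\cD\to Z$ has markings $p_1,\dots,p_m$ besides the first $k$,
and carries a line bundle $N$. On the stack of stable sections we then have
the divisor classes
\[
h_i=c_1(L|_{p_i}),\qquad\varpi=\pi_*\bigl(c_1(N)\,c_1(L)\bigr).
\]

\begin{theorem}\label{thm:main}
Fix $G\supset T$, $V$ and $g,k,d$ with $2g-2+k>0$. There exist a smooth
projective scheme $Z$, a family $\cD\to Z$ of twisted curves of genus $g$
with $k+m$ markings, a line bundle $N$ and a $G$-bundle $P$ with a Borel
reduction on $\cD$, and a polynomial
\[
\zeta\in A^*(Z)[h_1,\dots,h_m,\varpi],
\]
such that the following holds for every admissible $X\subset\PP(V)$ and every
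class $\hat A\in H_2(\hat X)$ of degree $d$.

{\rm(i)} The class $\zeta\cap[\Mb(X_P/Z,A)]^\vir$ is represented by a cycle
supported on sections with values in $X^\sst$. The image of this cycle in
$\Mb_{g,k}(\hat X,\hat A)$ is the virtual class.

{\rm(ii)} Let $P_T$ be the $T$-bundle induced by the Borel reduction, and put
$\bar X=P_T\times_TX$. For all $\alpha\in H_G^*(X)^{\otimes k}$ and
$\eta\in H^*(\Mb_{g,k})$,
\begin{equation}\label{eq:main}
GW^{g,k}_{\hat X,\hat A}(\hat\alpha;\eta)
=\int_{[\Mb(\bar X/Z,A)]^\vir}\mathrm{ev}^*\alpha\cup\eta\cup\zeta .
\end{equation}
\end{theorem}

By the surjectivity of the Kirwan map, \eqref{eq:main} accounts for all GW
classes of $\hat X$. The ambient quotient $\PP(V)\invq G$ may be singular,
and nothing is assumed about $X\invq T$.

\begin{proof}
\emph{The family.} Take $Z$, $\cC^\natural$ and $P$ from
Proposition \ref{prop:bridge}. After an alteration, $P$ has a Borel reduction
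on the generic fibre \cite{DS}. After another, this reduction extends, with
the $k+m$ marked points, to a family $\cD$ of twisted stable maps to the flag
bundle of $P$. The projection $\cD\to\cC^\natural$ is a contraction, and we
pull back $P$, $N$ and $\Lambda$ to $\cD$. Alter $Z$ once more so that each
$y_i$ extends to a section of $\PP(V_P)$ over the marking $p_i$ of $\cD$.
Wherever $P$ is pulled back from $\cC$ near $p_i$, this section agrees with
the earlier $y_i$ by density. None of these choices involves $X$.

\emph{The first condition.} On $\Mb(X_P/Z,A)$, the equations $u(p_i)=y_i$
define the zero scheme $\cG$ of a section of
\[
\cE_1=\bigoplus_i\Hom(\ker y_i,L|_{p_i}).
\]
A point $u:C'\to X_P$ of $\cG$ induces a section $\sigma$ of $\PP(U)$ over
$\tilde C$. We check the hypothesis of Proposition \ref{prop:inner}(iii) by
distributing the total degree $d$ of $L$.
\begin{itemize}
\item The degree on the components coming from $C$ is at least
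$\deg\sigma^*\cO(1)-2n_0$, by Proposition \ref{prop:bridge}(iii).
\item The degree on the components coming from the chains of $\cC^\natural$
is at least $-(2n+1)n_0$, by Proposition \ref{prop:bridge}(ii).
\item The remaining components map into fibres of $X_P\to\cC^\natural$ and
have non-negative degree. If $i$ is ordinary and $\sigma(p_i)\ne y_i$, the
tree over $p_i$ has degree at least one.
\end{itemize}
The hypothesis follows. So $u$ is generically semi-stable on each component
of $C$.

\emph{The second condition.} Since $r$ divides $b$, the bundle
$M=L^b\otimes\Lambda$ descends to the coarse curve of $C'$, and the resultant
is defined. Collect in \eqref{eq:res} the factors lying over each $p\in C$.
The total exponent of $\ell(p)$ is at least $\epsilon_p$, which is
non-negative by Proposition \ref{prop:positive}. So at each point of $\cG$,
the resultant is a non-zero polynomial divisible by
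$\ell(p)^{\epsilon_p}$. Locally on $\cG_{\rm red}$, its coefficients are
obtained by interpolation from its values at finitely many general $\ell$.
They are therefore regular, and $\Psi$ defines a section of $\cE_0$ on
$\cG_{\rm red}$.

At a zero of this section, $\Psi$ spans $\psi$ and is semi-stable. By
Lemma \ref{lm:res}(i) all $\epsilon_p$ vanish. By
Proposition \ref{prop:positive}, the pair $(U,q)$ descends to $\cC$ near the
fibre $C$, and $u$ comes from a map $C\to\hat X$ of class $\hat A$. In
particular $\hat C=C$, the bundle belongs to $\fB$, and each $y_i=u(p_i)$
lies in $X^\sst$. Thus $z\in Z^\circ$, and the zero locus is contained in the
open substack
\[
\cH\times_\fB Z^\circ\subset\Mb(X_P/Z,A).
\]

\emph{The virtual classes.} On this open substack the virtual class is the
pull-back of $[Z^\circ]$ for the obstruction theory $R\pi_*u^*T_{X_P/\cC}$ of
$\cH\to\fB$, since contractions do not change cohomology. Let $\hat u$ be the
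map to $\hat X$ induced by $u$. The exact sequence
\[
0\to\mathrm{ad}\,P\to u^*T_{X_P/\cC}\to\hat u^*T_{\hat X}\to0
\]
shows that the virtual pull-back of $[\fB]$ is $[\cH]^\vir$. On the smooth
$\cH$-scheme $\cH\times_\fB\cU$, the section of $\cE_1$ cuts out the graph of
$(u(p_i))_i$, transversally on each fibre. So applying $e(\cE_1)$ to the
virtual pull-back of $[\cU]$ gives $[\cH]^\vir$ again.

By Proposition \ref{prop:inner}(iv), $[Z^\circ]$ pushes forward to
$\deg(Z^\circ/\cU)$ times the class of our component of $\cU$. Put
\[
\zeta=\frac{\gamma^g\,e(\cE_0)\,e(\cE_1)}{c_0\deg(Z^\circ/\cU)},
\]
and take the disjoint union of these data over the components of $\cU$. Then
the localized class $\zeta\cap[\Mb(X_P/Z,A)]^\vir$ pushes forward to
$c_0^{-1}\gamma^ge(\cE_0)\cap[\cH]^\vir$ on $\cH_\psi$.
Proposition \ref{prop:outer} now gives (i). The class $\zeta$ has the stated
form, because $c_1\langle N,M\rangle$ is $b\varpi$ plus a class from $Z$.

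\emph{Passing to the torus.} On the support of this cycle,
$\mathrm{ev}^*\alpha$ is the pull-back of $\mathrm{ev}^*\hat\alpha$. So (i)
gives \eqref{eq:main} with $X_P$ in place of $\bar X$. Conjugating the Borel
reduction by a regular dominant cocharacter produces a bundle on
$\cD\times\mathbb A^1$ which is $P$ at $1$ and $P_T\times_TG$ at $0$. Its
stack of stable sections is proper over $\mathbb A^1$, and the virtual class
and all insertions are defined over $\mathbb A^1$. The integral is therefore
the same at $0$ and at $1$.
\end{proof}

\subsection{An example}\label{ss:example}
A slice at a single point cannot replace $\zeta$. Following
\cite[4.1.1]{Ha}, let $G=\mathbb C^*/\{\pm1\}$ act on $X=\PP^3$ with weights
$(1,1,-1,-1)$, linearized in $\cO(2)$. The action on $X^\sst$ is free and
$\hat X=\PP^1\times\PP^1$. Let $A$ be the class of a conic, so that
$\hat A=(2,2)$, and take $k=7$. Both varieties are homogeneous, and
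(a2)--(a4) hold.

A point of $\hat X$ corresponds to a line in $\PP^3$, and Halic's slice is a
plane. With seven point insertions, the right side of $(*)$ counts the conics
through a point which meet six lines. There are $18$ of them
\cite[\S20]{Sch}. The left side counts the singular members of a general
pencil of curves of bidegree $(2,2)$. This is the Euler number of $\hat X$
blown up in eight points, which is $12$.

\section{Application: a sum over graphs}\label{s:graphs}

We finally remove the auxiliary family from the formula. Let $T_r$ be the
$r$-torsion subgroup of $T$. By the equivariant GW classes of $[X/T_r]$ I
mean the $T$-equivariant push-forwards of its virtual classes, with
insertions, to the stacks $\Mb_{g',k'}(BT_r)$ \cite{AGV}.

A \emph{football} is a projective line which is stacky at most at its two
poles. A $T$-bundle on it defines an $X$-bundle. Stable sections are defined
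as before, with the poles marked. Integrals over them are genus zero
invariants of this bundle. For an ordinary $\PP^1$ they are the invariants
which define the Seidel and shift operators \cite{Ir}.

\begin{theorem}\label{thm:graphs}
Fix $\eta$. The invariant $GW^{g,k}_{\hat X,\hat A}(\hat\alpha;\eta)$ is a
finite linear combination, with coefficients independent of $X$ and $\alpha$,
of numbers obtained from graphs as follows.

Attach to each vertex an equivariant GW class of $[X/T_r]$ of genus at most
$g$, and to each edge an equivariant invariant of sections over a football.
Insert $\alpha$, powers of $c_1(L)$ and classes from the footballs, and
contract along the flags by the Poincar\'e pairing. Sum over the
decompositions of $A$, evaluate on a homology class of
$\prod_v\Mb_{g_v,k_v}(BT_r)$, and take a coefficient of the resulting
polynomial in the equivariant parameters.
\end{theorem}

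\begin{proof}
Write $P_T$ as a tuple of line bundles $P_i$. The powers $P_i^r$ descend to
the coarse space of $\cD$, which is projective. Write them and $N$ as
differences of very ample bundles, so that they are pulled back from a
product of projective spaces. Let $B$ be the $T_r$-gerbe over this product
obtained by extracting $r$-th roots of the bundles which induce the $P_i^r$.
Then $P_T$ and $N$ are pulled back from $B$. The map $\cD\to B$ is
representable by Proposition \ref{prop:bridge}(i), so it defines a morphism
$Z\to\Mb_{g,k+m}(B)$.

A finite cover $H$ of the coordinate torus acts on $B$ and on these bundles.
Choose an equivariant compactification $\tilde Z$ of $H\times Z$ to which the
morphism to $\Mb_{g,k+m}(B)$ extends, and which is a smooth Deligne--Mumford
stack with projective coarse space. For each monomial in the $h_i$ and
$\varpi$, integration of its product with $\mathrm{ev}^*\alpha$ over the
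stable sections gives a class in $H^*_H(\tilde Z)$. Restricting to $Z$, we
see that \eqref{eq:main} is a linear function of these classes, and that the
function does not depend on $X$ or $\alpha$. Restriction from
$H^*_H(\tilde Z)$ to the fixed locus is injective. So \eqref{eq:main} is also
such a function of their restrictions to the fixed components.

An $H$-fixed stable map to $B$ consists of subcurves mapped to fixed points
$BT_r$ and of footballs covering coordinate lines. This defines a graph which
is constant on each fixed component. After a finite cover of the component we
may cut the family at the corresponding nodes. At such a node the stack of
contractions has the reduced equation $\prod\tau_j=0$, by \eqref{eq:chain}.
Its branches correspond to the ways of cutting the chain. The obstruction
theories before and after cutting differ by the tangent space of the twisted
sector at the node.

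As in the splitting axiom \cite{Be,AGV}, the virtual class is therefore the
push-forward of the product of the virtual classes of the pieces, intersected
with the diagonals, up to a factor depending only on the graph. Stable
sections over the vertex curves are stable maps to $[X/T_r]$, and those over
the edges are sections over footballs. Finally, $\varpi$ is the sum of the
corresponding classes of the pieces. Its powers are obtained by adding
markings with the insertion $c_1(N)c_1(L)$.
\end{proof}

\noindent\emph{What is left open?} The class $\zeta$ is an explicit product
of Euler classes, but the base $Z$ is obtained by alterations, and I have no
closed formula for the coefficients in Theorem \ref{thm:graphs}. Nor do I
eliminate the finite group $T_r$ from that theorem, or treat actions with
non-trivial finite stabilizers on $X^\sst$.

\end{document}
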